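\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bfp}{\mathbf{p}}
\newcommand{\bfq}{\mathbf{q}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Kneser--Poulsen conjecture for intersections of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

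\begin{abstract}
According to the Kneser--Poulsen conjecture, the volume of a finite union of balls cannot drop when the centers are moved apart. We prove this in the Euclidean space $\bbE^d$ and on the sphere $\bbS^d$ whenever, before the move, each intersection of two balls meets at most $d+3$ of the other balls. The previous bound in $\bbE^d$ was $d+1$. More generally, such an intersection may meet any number of balls, provided that certain vectors attached to them span a space of dimension at most $d+5$. For $d=2$ this condition always holds, and the conjecture follows on $\bbS^2$ without any restriction. We also prove it without restriction in the hyperbolic plane.
\end{abstract}

\maketitle

\section{Notation}
Let $d\ge2$. We work in the Euclidean space $\bbE^d$, on the unit sphere $\bbS^d\subset\bbE^{d+1}$, or in the hyperbolic plane $\bbH^2$. In each of these spaces $\dist$ is the distance, $\Vol$ is the volume, and $B(x,r)$ is the closed ball with center $x$ and radius $r$. Radii are positive, and on the sphere they are less than $\pi$. We write $x_+=\max\{x,0\}$.

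A configuration $\bfq=(\bfq_1,\dots,\bfq_N)$ is an \emph{expansion} of $\bfp=(\bfp_1,\dots,\bfp_N)$ if $\dist(\bfp_i,\bfp_j)\le\dist(\bfq_i,\bfq_j)$ for all $i,j$. A pair $i,j$ for which this inequality is strict is called \emph{stretched}. Given radii $\bfr=(r_1,\dots,r_N)$, we attach to each index $k$ a vector $\bfv_k\in\bbR^{2d+3}$:
$$
\bfv_k=
\begin{cases}
\bigl(1,\ \bfp_k,\ \bfq_k,\ |\bfp_k|^2-r_k^2,\ |\bfq_k|^2-r_k^2\bigr)&\text{in }\bbE^d,\\[2pt]
\bigl(\bfp_k,\ \bfq_k,\ \cos r_k\bigr)&\text{on }\bbS^d.
\end{cases}
$$
The \emph{rank} of a set $I$ of indices is the dimension of the linear span of the vectors $\bfv_k$, $k\in I$. It does not change when $\bfp$ or $\bfq$ is moved by an isometry.

For $i\ne j$, let $I_{ij}$ be the set of all $k$ such that the interiors of $B(\bfp_i,r_i)$, $B(\bfp_j,r_j)$ and $B(\bfp_k,r_k)$ have a common point. If this set is not empty, it contains $i$ and $j$.

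\section{Introduction}
Poulsen~\cite{Poulsen} and Kneser~\cite{Kneser} proposed the first inequality below for congruent Euclidean balls. Both inequalities are now studied for arbitrary radii in spaces of constant curvature; see the survey~\cite{BLN}.

\begin{conj}\label{KP}
For every expansion $\bfq$ of $\bfp$ and all radii $\bfr$,
\begin{align}
\Vol\left[\bigcup_{k=1}^N B(\bfp_k,r_k)\right]&\le\Vol\left[\bigcup_{k=1}^N B(\bfq_k,r_k)\right],\label{Union}\\
\Vol\left[\bigcap_{k=1}^N B(\bfp_k,r_k)\right]&\ge\Vol\left[\bigcap_{k=1}^N B(\bfq_k,r_k)\right].\label{Inter}
\end{align}
\end{conj}

Bezdek and Connelly~\cite{BC} proved the conjecture in $\bbE^2$, and for $N\le d+3$ balls in $\bbE^d$. Gorbovickis~\cite{Gor} found a local form of the second result: inequality~(\ref{Union}) holds in $\bbE^d$ for every $N$, if each intersection of two of the initial balls meets at most $d+1$ other balls. Recently the bound on the total number of balls was raised to $N\le d+4$ by Wu and Peng~\cite{WP}, and to $N\le d+5$ by Arman, Bondarenko, Prymak and Radchenko~\cite{ABPR}. Our main theorem contains all of these statements.

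\begin{theorem}\label{MainTh}
Let $\bfq$ be an expansion of $\bfp$ in $\bbE^d$ or on $\bbS^d$, where $d\ge2$, and let $\bfr$ be a vector of radii.

(i) If $I_{ij}$ has rank at most $d+5$ for every stretched pair $i,j$, then inequality~(\ref{Union}) holds.

(ii) If $\{1,\dots,N\}$ has rank at most $d+5$, then both~(\ref{Union}) and~(\ref{Inter}) hold.
\end{theorem}

The rank of a set is at most its cardinality. Hence the bound $d+1$ of~\cite{Gor} can be replaced by $d+3$, and the result extends to the sphere:

\begin{corollary}\label{CountCol}
Let $B(\bfp_k,r_k)$, $1\le k\le N$, be balls in $\bbE^d$ or on $\bbS^d$. If no intersection of two of them shares interior points with more than $d+3$ of the remaining balls, then~(\ref{Union}) holds for every expansion $\bfq$ of $\bfp$.
\end{corollary}

Theorem~\ref{MainTh} also applies when arbitrarily many balls overlap. For $d=3$ the vectors $\bfv_k$ have nine coordinates, so one linear relation between the coordinates is enough. For $d=4$ two relations are enough. Expanding the squares in the following conditions produces such relations.

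\begin{corollary}\label{ThreeCol}
Inequalities~(\ref{Union}) and~(\ref{Inter}) hold for an expansion of any number of balls in $\bbE^3$, if for some points $o,o'$ one of the three quantities
$$
|\bfp_k-o|^2-|\bfq_k-o'|^2,\qquad |\bfp_k-o|^2-r_k^2,\qquad |\bfq_k-o'|^2-r_k^2
$$
is independent of $k$. They hold in $\bbE^4$ if the last two quantities are both independent of $k$.
\end{corollary}

In $\bbE^3$ this covers arbitrary radii if each of $\bfp$ and $\bfq$ lies on a sphere, or if one center keeps its distances to all the others. It covers congruent balls if just one of $\bfp$ and $\bfq$ lies on a sphere. The special case in which the boundary spheres of one configuration pass through a common point is known in all dimensions~\cite[Theorem~1.3]{ABPR}.

For $d=2$ we have $2d+3=d+5$, so the rank condition is void. The proof in this dimension is short and can be adapted to the hyperbolic plane.

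\begin{theorem}\label{PlaneTh}
Conjecture~\ref{KP} is true on $\bbS^2$ and in $\bbH^2$, for any number of disks and arbitrary radii.
\end{theorem}

On $\bbS^d$ the conjecture was proved for $N\le d+1$ by Gromov~\cite{Gromov} and for hemispheres by Bezdek and Connelly~\cite{BC04}. On $\bbS^2$ and in $\bbH^2$, Gorbovickis~\cite{Gor18} proved~(\ref{Union}) when the union of the disks centered at $\bfq$ has simply connected interior. Inequality~(\ref{Inter}) in $\bbH^2$ is due to Csik\'os and Horv\'ath~\cite{CH}. To our knowledge the other assertions of Theorem~\ref{PlaneTh} were open.

We do not settle the conjecture in any dimension $d\ge3$, nor the case of $d+6$ arbitrary balls. Note that Theorem~\ref{MainTh} with $d+6$ in place of $d+5$ would contain the whole conjecture in $\bbE^3$. See also Remark~\ref{LimitRem}.

We prove Theorem~\ref{MainTh} on the sphere first. The two configurations are encoded by a single polyhedral set in $\bbE^{2d+2}$, and the change of volume is expressed through integrals over its faces of codimension two, which we call walls. The weight in these integrals changes sign. The rank condition, however, makes each wall agree with a cone or a cylinder wherever the weight is nonzero, and for such a set the integral is nonnegative, regardless of the number of its facets. We pass to $\bbE^d$ by a variant of Pogorelov's map~\cite{Pogorelov}, which preserves expansions and does not increase ranks.

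Several ingredients come from earlier work. The wall formula is an analogue of Csik\'os's formula~\cite{Csikos} along the motion of~\cite{Alexander,BC}, and it is derived as in Slepian's comparison theorem~\cite{Slepian}. Changing the dimension by repeated differentiation, and localizing each wall by a Kirszbraun-type argument, are ideas of~\cite{Gor}. Splitting a wall into rays and integrating over time is the idea of~\cite{ABPR}, and Lemma~\ref{PlanarLemma} is a form of their Lemma~5.1. The Euclidean case of Corollary~\ref{CountCol} essentially combines these last two sources. The rank criterion, its spherical form and the proof of Theorem~\ref{PlaneTh} are the further contributions of this paper. That proof uses one-sided versions of \'Asgeirsson's mean value theorem~\cite{Asgeirsson}; a mean value identity for hyperbolas in four variables appears in~\cite{CG}.

\section{A polyhedral set and its walls}\label{WallSec}
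Let $\bfq$ be an expansion of $\bfp$ on $\bbS^d$, and put $n=d+1$. After deleting repeated balls we may assume that the vectors $\bfv_k$ are distinct. The numbers
$$
A_{ij}=\ip{\bfp_i}{\bfp_j}-\ip{\bfq_i}{\bfq_j}
$$
are nonnegative, vanish for $i=j$, and are positive exactly for the stretched pairs. For $z=(X,Y)\in\bbE^n\times\bbE^n$ let
$$
\ell_k(z)=\ip{X}{\bfp_k}+\ip{Y}{\bfq_k}-\cos r_k,\qquad
K=\{z\mid \ell_k(z)<0\text{ for all }k\}.
$$
A point $x\in\bbS^d$ lies outside all the balls $B(\bfp_k,r_k)$ if and only if $(x,0)\in K$. It lies outside all the balls $B(\bfq_k,r_k)$ if and only if $(0,x)\in K$.

Fix a smooth nonincreasing function $\eta$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. As $\varepsilon\downarrow0$, the functions $F_\varepsilon=\prod_k\eta(\ell_k/\varepsilon)$ converge pointwise to the indicator function $1_K$. Since $A_{kk}=0$, the chain rule gives
\begin{equation}\label{LF}
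(\Delta_X-\Delta_Y)F_\varepsilon=\frac{2}{\varepsilon^2}\sum_{i<j}A_{ij}\,
\eta'\Bigl(\frac{\ell_i}{\varepsilon}\Bigr)\eta'\Bigl(\frac{\ell_j}{\varepsilon}\Bigr)
\prod_{k\ne i,j}\eta\Bigl(\frac{\ell_k}{\varepsilon}\Bigr)\ge0 .
\end{equation}

\begin{deff}
For a stretched pair $i,j$, let $\Pi_{ij}=\{\ell_i=\ell_j=0\}$. The \emph{wall} of this pair is the set
$$
W_{ij}=\{z\in\Pi_{ij}\mid \ell_k(z)<0\text{ for all }k\ne i,j\}.
$$
\end{deff}

Only the part of a wall inside the open set $\Omega=\{(X,Y)\mid |X|+|Y|<1\}$ will matter. The next lemma shows that this part is determined by the balls with indices in $I_{ij}\cup\{i,j\}$.

\begin{lemma}\label{LocalLemma}
Let $d\ge3$, let $i,j$ be a stretched pair, and let $k\ne i,j$.

(i) The affine subspace $\Pi_{ij}$ has codimension two, and $\ell_k$ does not vanish identically on it.

(ii) If $k\notin I_{ij}$, then $\ell_k<0$ almost everywhere on $\Pi_{ij}\cap\Omega$.
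\end{lemma}

\begin{proof}
(i) The matrix $(A_{lm})$ is the Gram matrix of the gradients $\nabla\ell_l=(\bfp_l,\bfq_l)$ for the bilinear form $\ip{X}{X'}-\ip{Y}{Y'}$. Since $A_{ii}=A_{jj}=0<A_{ij}$, the gradients of $\ell_i$ and $\ell_j$ are independent. Suppose that $\ell_k$ vanishes on $\Pi_{ij}$, so that $\ell_k=\alpha\ell_i+\beta\ell_j$. Then $0=A_{kk}=2\alpha\beta A_{ij}$, and we may assume that $\beta=0$. Now $|\alpha|=1$ and $\alpha A_{ij}=A_{kj}\ge0$. Hence $\ell_k=\ell_i$, which contradicts $\bfv_k\ne\bfv_i$.

(ii) By part~(i), it suffices to show that $k\in I_{ij}$ if $\ell_k(z)>0$ for some $z\in\Pi_{ij}\cap\Omega$. Moving $z$ slightly, we find $(X,Y)\in\Omega$ at which $\ell_i$, $\ell_j$ and $\ell_k$ are all positive. Let $c_i,c_j,c_k\ge0$ have sum $1$. Since all $A_{lm}$ are nonnegative, $|\sum c_l\bfq_l|\le|\sum c_l\bfp_l|$, and therefore
$$
\sum c_l\cos r_l<|X|\Bigl|\sum c_l\bfp_l\Bigr|+|Y|\Bigl|\sum c_l\bfq_l\Bigr|
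\le\max_{|x|\le1}\sum c_l\ip{x}{\bfp_l}.
$$
By the minimax theorem there is a point $x$ with $|x|\le1$ and $\ip{x}{\bfp_l}>\cos r_l$ for $l=i,j,k$. As $n\ge4$, we can move $x$ onto $\bbS^d$ along a line orthogonal to $\bfp_i,\bfp_j,\bfp_k$. This gives a common interior point of the three balls.
\end{proof}

\section{Radial weights and their projections}
In this section and the next two we assume that $d\ge3$, that is, $n\ge4$.

Let $\cD$ be the space of smooth functions on $[0,\infty)$ that vanish on $[1,\infty)$. Define operators on $\cD$ by
$$
T_m\theta(s)=\int_{\bbE^m}\theta(s+|y|^2)\,dy\quad(m\ge1),\qquad T_0\theta=\theta.
$$
They commute with differentiation, and $T_lT_m=T_{l+m}$. Polar coordinates give $T_2\theta(s)=\pi\int_s^\infty\theta$, so $T_2$ is invertible, with inverse $\theta\mapsto-\theta'/\pi$. Since $T_m^2=T_2^m$, every $T_m$ is invertible. Thus for each $w\in\cD$ there is $\theta\in\cD$ such that
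\begin{equation}\label{ThetaDef}
T_{n-4}\theta=-w',\qquad\text{and consequently}\qquad -T_n\theta'=T_4w''=\pi^2w.
\end{equation}

For $0<t<1$, $z=(X,Y)$ and $\theta\in\cD$ we put
$$
|z|_t^2=\frac{|X|^2}{1-t}+\frac{|Y|^2}{t},\qquad
\theta_t(z)=\frac{\theta(|z|_t^2)}{(t(1-t))^{n/2}}.
$$
The signed measure $\theta_t(z)\,dz$ is the image of $\theta(|\zeta|^2)\,d\zeta$ under the linear map
$$
D_t(x,y)=(\sqrt{1-t}\,x,\sqrt t\,y).
$$
By the Cauchy--Schwarz inequality $|X|+|Y|\le|z|_t$, so $\theta_t$ vanishes outside $\Omega$.

\begin{lemma}\label{ProjLemma}
Let $Z\subset\bbE^{2n}$ be a linear subspace of dimension $n+4$. There are orthonormal coordinates $z_1,\dots,z_{n+4}$ on $Z$ and functions
\begin{equation}\label{gDef}
g_l(t)=(1-t)\gamma_l+t(1-\gamma_l),\qquad 0\le\gamma_l\le1,
\end{equation}
of which at least four equal $t$ and at least four equal $1-t$, such that for all $\theta\in\cD$, $z\in Z$ and $0<t<1$,
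$$
\int_{Z^\perp}\theta_t(z+z')\,dz'=
(T_{n-4}\theta)\left(\sum_{l=1}^{n+4}\frac{z_l^2}{g_l(t)}\right)\prod_{l=1}^{n+4}g_l(t)^{-1/2}.
$$
For $n=4$ the left side means $\theta_t(z)$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $e_l=(X_l,Y_l)$ of $Z$ that diagonalizes the quadratic form $|X|^2$, and let $\gamma_l=|X_l|^2$. The vectors $X_l\in\bbE^n$ are pairwise orthogonal, so at least four of them vanish. The same is true of the $Y_l$, and $|Y_l|^2=1-\gamma_l$.

The vectors $g_l^{-1/2}D_te_l$ are orthonormal. Complete them to an orthonormal basis of $\bbE^{2n}$, and let $\zeta_1,\dots,\zeta_{2n}$ be the coordinates of $\zeta$ in this basis. Then $\ip{D_t\zeta}{e_l}=g_l^{1/2}\zeta_l$ for $l\le n+4$. Integrating $\theta(|\zeta|^2)$ over the other $n-4$ coordinates, we see that both sides of the formula are continuous densities of the orthogonal projection of $\theta_t(z)\,dz$ to $Z$.
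\end{proof}

The next lemma is a form of~\cite[Lemma~5.1]{ABPR}. We include a proof which, like the one in that paper, pairs the two ends of each chord through an extremum.

\begin{lemma}\label{PlanarLemma}
Let $g_1,\dots,g_{n+4}$ be as in Lemma~\ref{ProjLemma}, and let $\delta>0$. Let $y_0,\dots,y_{n+4}$ be affine functions of $\rho\in\bbR$, with $y_1,\dots,y_{n+4}$ not all constant. On the strip $\bbR\times(0,1)$ define
$$
G(\rho,t)=\sum_{l=1}^{n+4}\frac{y_l(\rho)^2}{g_l(t)}+\frac\delta t+\frac\delta{1-t},\qquad
h(\rho,t)=y_0(\rho)_+^{\,n+1}\prod_{l=1}^{n+4}g_l(t)^{-1/2}.
$$
Then for every nonnegative $w\in\cD$,
$$
-\int_0^1\!\!\int_\bbR w'(G)\,h\,d\rho\,dt\ge0.
$$
\end{lemma}

\begin{proof}
Each summand of $G$ has the form $y^2/g$ with $y,g$ affine and $g>0$, so it is convex. The sum is strictly convex on every line: this comes from the last two summands if $t$ varies along the line, and from a nonconstant $y_l$ otherwise. Since $g_l\le1$, the sublevel sets of $G$ are compact. Let $s_0$ be the minimum of $G$.

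We use polar coordinates about the minimum point and join opposite rays. It is then enough to fix a line through this point, with arc length $\sigma$ measured from it, and to prove that $-\int w'(G)h|\sigma|\,d\sigma\ge0$. From now on $G$ and $h$ are functions of $\sigma$. For $s>s_0$ the equation $G=s$ has two simple roots $\alpha<0<\beta$, and the last integral equals
$$
-\int_{s_0}^\infty w'(s)m(s)\,ds,\qquad\text{where}\quad
m(s)=\frac{\alpha h(\alpha)}{G'(\alpha)}+\frac{\beta h(\beta)}{G'(\beta)}\ge0 .
$$
If $m'\ge0$, this is $w(s_0)m(s_0+)+\int_{s_0}^\infty wm'\,ds\ge0$. So it remains to prove that $m'\ge0$.

Fix $s>s_0$, and write
$$
G(\sigma)-s=(\sigma-\alpha)(\sigma-\beta)\Lambda(\sigma),\qquad
\Psi=h/\Lambda^2,\qquad c=\beta-\alpha.
$$
At $\beta$ we have $G'=c\Lambda$ and $G''=2\Lambda+2c\Lambda'$. At $\alpha$ the same formulas hold with $-c$ in place of $c$. Each root moves with velocity $1/G'$ as $s$ varies, hence
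\begin{align*}
c^2m'(s)&=(\sigma\Psi)'(\alpha)+(\sigma\Psi)'(\beta)-\frac2c\bigl(\beta\Psi(\beta)-\alpha\Psi(\alpha)\bigr)\\
&=\beta\bigl(\Psi'(\beta)-\kappa\bigr)+\alpha\bigl(\Psi'(\alpha)-\kappa\bigr),
\qquad \kappa=\frac{\Psi(\beta)-\Psi(\alpha)}{c}.
\end{align*}
Both terms are nonnegative if $\Psi$ is convex, which we now check.

The function $\Lambda(\sigma)$ is the second divided difference of $G$ at $\alpha,\beta,\sigma$. Consider one summand $y^2/g$. If $g$ is constant on our line, its divided difference is $(y')^2/g$. Otherwise $y^2/g$ is an affine function plus $C/g$ with $C\ge0$, and its divided difference is $C(g')^2/(g(\alpha)g(\beta)g(\sigma))$. Thus $\Lambda=\sum c_l/g_l$ with constants $c_l\ge0$, not all zero. By~(\ref{gDef}),
$$
\frac{t(1-t)}{g_l(t)}=\left(\frac{\gamma_l}{t}+\frac{1-\gamma_l}{1-t}\right)^{-1}
$$
is a weighted harmonic mean of $t$ and $1-t$, and so is concave. Therefore $H=t(1-t)\Lambda$ is positive and concave in $\sigma$.

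Number the $g_l$ so that the last eight are four copies of $t$ and four copies of $1-t$. Then
$$
\Psi=\frac{(y_0)_+^{\,n+1}}{M^{n/2}},\qquad M=H^{4/n}\prod_{l=1}^{n-4}g_l^{1/n}.
$$
The function $M$ is a weighted geometric mean of positive concave functions, hence concave. For $b>0$ and $a\ge b+1$, the function $x_+^a/y^b$ is convex on $\bbR\times(0,\infty)$ and nonincreasing in $y$. Taking $a=n+1$ and $b=n/2$ shows that $\Psi$ is convex.
\end{proof}

\section{The weighted volumes of the walls}
Fix a nonnegative function $w\in\cD$, and let $\theta\in\cD$ be given by~(\ref{ThetaDef}). For a stretched pair $i,j$, let $\mu_{ij}$ be Lebesgue measure on $\Pi_{ij}$ and on its translates, normalized so that $dz=d\mu_{ij}\,d\ell_i\,d\ell_j$.

\begin{deff}
The \emph{weighted volume} of the wall $W_{ij}$ is
$$
V_{ij}=\int_0^1\!\!\int_{W_{ij}}\theta_t\,d\mu_{ij}\,dt.
$$
\end{deff}

This integral converges absolutely by the following estimate.

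\begin{lemma}\label{BoundLemma}
There is an integrable function $b_{ij}$ on $(0,1)$ such that, for every translate $\Pi$ of $\Pi_{ij}$,
$$
(t(1-t))^{-n/2}\,\mu_{ij}\{z\in\Pi\mid |z|_t\le1\}\le b_{ij}(t).
$$
\end{lemma}

\begin{proof}
Substitute $z=D_t\zeta$. As functions of $\zeta$, both $\ell_i$ and $\ell_j$ have unit gradients, and the inner product of these gradients is $c(t)=\ip{\bfp_i}{\bfp_j}-tA_{ij}$. So the left side is $(1-c(t)^2)^{-1/2}$ times the volume of a $(2n-2)$-dimensional section of the unit ball. The first factor is integrable, because $c$ is affine, nonconstant, and has values in $[-1,1]$.
\end{proof}

The rank condition is used only in the next lemma.

\begin{lemma}\label{KeyLemma}
If the pair $i,j$ is stretched and $I_{ij}$ has rank at most $d+5$, then $V_{ij}\ge0$.
\end{lemma}

\begin{proof}
For $\delta>0$, define $V_{ij}^\delta$ in the same way as $V_{ij}$, but with $\theta(|z|_t^2)$ replaced by
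$$
\theta\Bigl(|z|_t^2+\frac\delta t+\frac\delta{1-t}\Bigr).
$$
By Lemma~\ref{BoundLemma} and dominated convergence, $V_{ij}^\delta\to V_{ij}$ as $\delta\to0$. So it suffices to prove that $V_{ij}^\delta\ge0$. The new integrand has compact support in $\Omega\times(0,1)$, which justifies the uses of Fubini's theorem below.

Let $I=I_{ij}\cup\{i,j\}$. By Lemma~\ref{LocalLemma}(ii), the integral does not change if $W_{ij}$ is replaced by
$$
W=\{z\in\Pi_{ij}\mid \ell_k(z)<0\text{ for all }k\in I\setminus\{i,j\}\}.
$$
The affine functions $\ell_k$, $k\in I$, span a space of dimension at most $d+5=n+4$. Since $n+4\le2n$, we can choose a linear subspace $Z\subset\bbE^{2n}$ of dimension $n+4$ that contains their gradients. Then $W=P+Z^\perp$, where $P=W\cap Z$ is an open subset of the $(n+2)$-dimensional affine space $\Pi_{ij}\cap Z$. We integrate over $Z^\perp$, applying Lemma~\ref{ProjLemma} to a translate of $\theta$ and using~(\ref{ThetaDef}). This shows that $V_{ij}^\delta$ is a positive multiple of
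\begin{equation}\label{Reduced}
-\int_0^1\!\!\int_P w'\left(\sum_{l=1}^{n+4}\frac{z_l^2}{g_l(t)}+\frac\delta t+\frac\delta{1-t}\right)\prod_{l=1}^{n+4}g_l(t)^{-1/2}\,dz\,dt.
\end{equation}

Suppose first that the functions $\ell_k$, $k\in I$, have a common zero. Its orthogonal projection $z^*$ to $Z$ is also a common zero, so $P$ is a cone with apex $z^*$. Polar coordinates about $z^*$ express Lebesgue measure on $P$ as an integral of the measures $\rho_+^{n+1}d\rho$ on lines $\rho\mapsto z^*+\rho e$.

Suppose next that there is no common zero. Then some linear combination of these functions is a nonzero constant, so their gradients span a space of dimension at most $n+3$. Hence $Z$ contains a unit vector $e$ orthogonal to all these gradients, and $P$ is a union of lines parallel to $e$. Lebesgue measure on $P$ is an integral of the measures $d\rho$ on these lines.

In both cases the lines do not depend on $t$. On each line the coordinates $z_l$ are affine functions of $\rho$, not all constant. The contribution of the line to~(\ref{Reduced}) is therefore nonnegative by Lemma~\ref{PlanarLemma}, with $y_0=\rho$ in the first case and $y_0=1$ in the second.
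\end{proof}

\section{Interpolation between $\bfp$ and $\bfq$}
We keep the functions $w$ and $\theta$ of the previous section, and relate the numbers $V_{ij}$ to the two unions of balls.

\begin{lemma}\label{PathLemma}
With the sum taken over the stretched pairs $i<j$,
\begin{equation}\label{PathEq}
2\pi^2\int_{\bbE^n}\bigl(1_K(x,0)-1_K(0,x)\bigr)w(|x|^2)\,dx=\sum A_{ij}V_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le t\le1$ consider the continuous function
$$
J(t)=-\int_{\bbE^{2n}}F_\varepsilon(D_t\zeta)\,\theta'(|\zeta|^2)\,d\zeta .
$$
By~(\ref{ThetaDef}),
$$
J(0)=\pi^2\int_{\bbE^n}F_\varepsilon(x,0)w(|x|^2)\,dx,\qquad
J(1)=\pi^2\int_{\bbE^n}F_\varepsilon(0,x)w(|x|^2)\,dx.
$$
For $0<t<1$ and $\zeta=(x,y)$ we differentiate and then integrate by parts, using that $2\zeta\,\theta'(|\zeta|^2)$ is the gradient of $\theta(|\zeta|^2)$:
\begin{align*}
J'(t)&=\int\left(\frac{\ip{x}{\nabla_XF_\varepsilon(D_t\zeta)}}{2\sqrt{1-t}}-\frac{\ip{y}{\nabla_YF_\varepsilon(D_t\zeta)}}{2\sqrt t}\right)\theta'(|\zeta|^2)\,d\zeta\\
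&=-\frac14\int(\Delta_X-\Delta_Y)F_\varepsilon(z)\,\theta_t(z)\,dz .
\end{align*}
Together with~(\ref{LF}) this gives
\begin{equation}\label{EpsEq}
2\bigl(J(0)-J(1)\bigr)=\sum A_{ij}\int_0^1R_{ij}^\varepsilon(t)\,dt,
\end{equation}
where
$$
R_{ij}^\varepsilon(t)=\int_{-1}^0\!\int_{-1}^0\eta'(\alpha)\eta'(\beta)
\int_{\{\ell_i=\varepsilon\alpha,\ \ell_j=\varepsilon\beta\}}\theta_t\prod_{k\ne i,j}\eta\Bigl(\frac{\ell_k}\varepsilon\Bigr)\,d\mu_{ij}\,d\alpha\,d\beta .
$$
Let $\varepsilon\to0$. The left side of~(\ref{EpsEq}) tends to the left side of~(\ref{PathEq}). By Lemma~\ref{LocalLemma}(i), at almost every point of $\Pi_{ij}$ all $\ell_k$ with $k\ne i,j$ are nonzero. Hence $R_{ij}^\varepsilon(t)\to\int_{W_{ij}}\theta_t\,d\mu_{ij}$ for each $t\in(0,1)$. By Lemma~\ref{BoundLemma} we have $|R_{ij}^\varepsilon|\le b_{ij}\max|\theta|$, so we may pass to the limit in the integral over $t$.
\end{proof}

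\begin{corollary}\label{SphereCol}
Theorem~\ref{MainTh} holds on $\bbS^d$ for $d\ge3$.
\end{corollary}

\begin{proof}
The function
$$
f(\rho)=\int_{\bbS^d}\bigl(1_K(\rho x,0)-1_K(0,\rho x)\bigr)\,dx
$$
is continuous for $\rho>0$, since a hyperplane meets a sphere in a null set. Under the assumption of part~(i), Lemmas~\ref{KeyLemma} and~\ref{PathLemma} show that $\int_0^1f(\rho)w(\rho^2)\rho^d\,d\rho\ge0$ for every nonnegative $w\in\cD$. Hence $f\ge0$ on $(0,1]$. The inequality $f(1)\ge0$ is~(\ref{Union}).

For part~(ii), apply part~(i) also to the complementary balls $B(-\bfp_k,\pi-r_k)$ and $B(-\bfq_k,\pi-r_k)$. Their vectors are $-\bfv_k$, so the rank is unchanged, and~(\ref{Union}) for these balls is~(\ref{Inter}) for the original ones.
\end{proof}

\section{Disks on the sphere and in the hyperbolic plane}
For $d=2$, averaging over both variables turns inequality~(\ref{LF}) into an inequality for the wave operator in two variables. The latter can be integrated along characteristics.

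\begin{lemma}\label{SMean}
If $F$ is smooth on $\bbE^3\times\bbE^3$ and $(\Delta_X-\Delta_Y)F\ge0$, then
$$
\int_{\bbS^2}F(x,0)\,dx\ge\int_{\bbS^2}F(0,y)\,dy .
$$
\end{lemma}

\begin{proof}
Consider the smooth function
$$
U(a,b)=ab\int_{\bbS^2}\!\int_{\bbS^2}F(ax,by)\,dx\,dy .
$$
In polar coordinates the Laplacian of $\bbE^3$ is $\partial_a^2+2a^{-1}\partial_a+a^{-2}\Delta_{\bbS^2}$, and the last term integrates to zero over the sphere. So for $a,b>0$,
$$
U_{aa}-U_{bb}=ab\int_{\bbS^2}\!\int_{\bbS^2}\bigl((\Delta_X-\Delta_Y)F\bigr)(ax,by)\,dx\,dy\ge0 .
$$
The derivative of $a\mapsto(U_a+U_b)(a,1-a)$ is $U_{aa}-U_{bb}$, so this function is nondecreasing on $[0,1]$. Its value at $0$ is $4\pi\int F(0,y)\,dy$, and its value at $1$ is $4\pi\int F(x,0)\,dx$.
\end{proof}

For the hyperbolic plane we use the form $[X,X']=X_0X_0'-X_1X_1'-X_2X_2'$ on $\bbR^3$, the operator $\Box=\partial_0^2-\partial_1^2-\partial_2^2$, and the cone
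$$
C=\{X\mid [X,X]\ge0,\ X_0\ge0\}.
$$
Then $\bbH^2=\{x\in C\mid [x,x]=1\}$ and $\cosh\dist(x,x')=[x,x']$.

\begin{lemma}\label{HMean}
Let $F$ be smooth on $\bbR^3\times\bbR^3$, and suppose that its restriction to $C\times C$ has compact support. If $(\Box_X-\Box_Y)F\le0$, then
$$
\int_{\bbH^2}F(x,0)\,dx\ge\int_{\bbH^2}F(0,y)\,dy .
$$
\end{lemma}

\begin{proof}
For $a,b>0$ put
$$
U(a,b)=ab\int_{\bbH^2}\!\int_{\bbH^2}F(ax,by)\,dx\,dy .
$$
This function vanishes when $a+b$ is large. In the coordinates $X=ax$ we have $\Box=\partial_a^2+2a^{-1}\partial_a-a^{-2}\Delta_{\bbH^2}$. The integrand has compact support, so as before we obtain $U_{aa}-U_{bb}\le0$.

To find the boundary behavior of $U$, integrate
$$
F(\tau,\varrho\cos\varphi,\varrho\sin\varphi;\ \tau',\varrho'\cos\varphi',\varrho'\sin\varphi')
$$
over $\varphi,\varphi'\in[0,2\pi]$. The result is smooth, and even in each of $\varrho$ and $\varrho'$. It is therefore a smooth function $\bar F(\tau,\varrho^2;\tau',\varrho'^2)$ of $\tau,\tau'$ and the two squares~\cite{Whitney}. The area element of $\bbH^2$ is $dx_0\,d\varphi$, so
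$$
U(a,b)=\int_a^\infty\!\!\int_b^\infty\bar F(\tau,\tau^2-a^2;\ \tau',\tau'^2-b^2)\,d\tau'\,d\tau .
$$
Thus $U$ is smooth on the closed quadrant $a,b\ge0$. When we differentiate in $b$ at $b=0$, only the lower limit of integration contributes, and likewise for $a$. Hence
\begin{equation}\label{Boundary}
U_b(1,0)=-2\pi\int_{\bbH^2}F(x,0)\,dx,\qquad U_a(0,1)=-2\pi\int_{\bbH^2}F(0,y)\,dy .
\end{equation}

The function $U_a-U_b$ is nonincreasing in the direction $(1,1)$ and vanishes far from the origin. So $U_b\le U_a$ on the whole quadrant. The function $U_a+U_b$ is nonincreasing in the direction $(1,-1)$. Therefore
$$
2U_b(1,0)\le(U_a+U_b)(1,0)\le(U_a+U_b)(0,1)\le2U_a(0,1),
$$
and~(\ref{Boundary}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PlaneTh}]
On $\bbS^2$, inequality~(\ref{LF}) lets us apply Lemma~\ref{SMean} to $F_\varepsilon$. Letting $\varepsilon\to0$, we find that the area left uncovered by the disks centered at $\bfp$ is at least the area left uncovered by those centered at $\bfq$. This is~(\ref{Union}), and~(\ref{Inter}) follows by passing to the complementary disks.

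In $\bbH^2$, put
$$
\ell_k(X,Y)=[X,\bfp_k]+[Y,\bfq_k]-\cosh r_k,
$$
and let $F=\Phi(\ell_1,\dots,\ell_N)$, where $\Phi(u)$ is one of the functions
$$
\prod_k\bigl(1-\eta(u_k/\varepsilon)\bigr)-1,\qquad \prod_k\eta(u_k/\varepsilon).
$$
Both vanish when all $u_k\ge0$. On $C\times C$ we have $\ell_k\ge c(X_0+Y_0)-\cosh r_k$ with some $c>0$, so the restriction of $F$ to $C\times C$ has compact support. For both choices $\partial_i\partial_j\Phi\ge0$ when $i\ne j$. Hence
$$
(\Box_X-\Box_Y)F=\sum_{i\ne j}\bigl([\bfp_i,\bfp_j]-[\bfq_i,\bfq_j]\bigr)\,\partial_i\partial_j\Phi\le0 .
$$
Apply Lemma~\ref{HMean} and let $\varepsilon\to0$. For the first choice of $\Phi$ the two integrals tend to the areas of the unions with a minus sign, which gives~(\ref{Union}). For the second choice they tend to the areas of the intersections, which gives~(\ref{Inter}).
\end{proof}

\section{From the sphere to the Euclidean space}
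Neither the distance inequalities nor the rank condition need survive a small perturbation of the data. We therefore use a map to the sphere that respects both exactly.

\begin{proof}[Proof of Theorem~\ref{MainTh}]
The spherical case is covered by Corollary~\ref{SphereCol} and Theorem~\ref{PlaneTh}. Let $\bfq$ be an expansion of $\bfp$ in $\bbE^d$. Fix $\tau$ with $0<\tau<\min_kr_k^2$, and put
$$
r_k'=\sqrt{r_k^2-\tau},\qquad
\alpha_k=\frac{|\bfq_k|^2-|\bfp_k|^2}4,\qquad
\beta_k=\frac{|\bfp_k|^2+|\bfq_k|^2-2r_k'^2}4 .
$$
For small $\varepsilon>0$ define
$$
P_k=(\varepsilon\bfp_k,\,1+\varepsilon^2\alpha_k),\qquad
Q_k=(\varepsilon\bfq_k,\,1-\varepsilon^2\alpha_k),\qquad
h_k=1+\varepsilon^2\beta_k .
$$
The vector $(P_k,Q_k,h_k)$ is the image of $\bfv_k$ under a linear map that does not depend on $k$. Moreover,
\begin{equation}\label{Pog}
\ip{P_i}{P_j}-\ip{Q_i}{Q_j}=\frac{\varepsilon^2}2\bigl(|\bfq_i-\bfq_j|^2-|\bfp_i-\bfp_j|^2\bigr).
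\end{equation}
In particular $P_k$ and $Q_k$ have the same length $\lambda_k$, and
$$
\lambda_k^2-h_k^2=\varepsilon^2r_k'^2+O(\varepsilon^4).
$$
Define centers and radii on $\bbS^d$ by
$$
\tilde\bfp_k=P_k/\lambda_k,\qquad \tilde\bfq_k=Q_k/\lambda_k,\qquad \cos\tilde r_k=h_k/\lambda_k .
$$
By~(\ref{Pog}), $\tilde\bfq$ is an expansion of $\tilde\bfp$, with the same stretched pairs as before. The rank of any set of indices for the spherical data is at most its rank for the Euclidean data.

We have $\tilde\bfp_k=(\varepsilon\bfp_k,1)+O(\varepsilon^2)$ and $\tilde r_k=\varepsilon r_k'+O(\varepsilon^3)$. Hence in the chart
$$
x\mapsto\bigl(\varepsilon x,\sqrt{1-\varepsilon^2|x|^2}\bigr)
$$
the ball $B(\tilde\bfp_k,\tilde r_k)$ lies between two Euclidean balls centered at $\bfp_k$ whose radii tend to $r_k'$ as $\varepsilon\to0$. The same holds for $\bfq$. Since $r_k'<r_k$, for small $\varepsilon$ each spherical set $I_{ij}$ is contained in the Euclidean set $I_{ij}$ defined by the radii $\bfr$. So the assumption of part~(i) or~(ii) passes to the spherical data, and the corresponding inequalities hold on $\bbS^d$.

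Divide these inequalities by $\varepsilon^d$ and let $\varepsilon\to0$. We obtain the Euclidean inequalities for the radii $r_k'$. Letting $\tau\to0$ finishes the proof.
\end{proof}

\begin{remark}\label{LimitRem}
Replacing $d+3$ in Corollary~\ref{CountCol} by $d+j(d)$, with any unbounded function $j$, would prove~(\ref{Union}) in every Euclidean space. Indeed, take an expansion of $N$ balls in $\bbE^d$, translated so that $\bfp_1=\bfq_1=0$, and choose $m\ge1$ with $j(d+m)\ge N-d-1$. Consider the balls with the same centers and radii in $\bbE^d\times\bbE^m$. Add to both configurations the $m+1$ balls of radius $R-\tau$ centered at $(0,Ru_l)$, where $u_0,\dots,u_m$ are the vertices of a regular simplex inscribed in the unit sphere of $\bbE^m$. Since $|\bfp_k|\le|\bfq_k|$, we get an expansion, and the improved corollary would apply to it. Subtract the volume of the union of the added balls and let $R\to\infty$. This compares the parts of the two original unions inside the prism $\{(x,y)\mid\ip{y}{u_l}<\tau\text{ for all }l\}$. Dividing by $\tau^m$ and letting $\tau\to0$ gives~(\ref{Union}) in $\bbE^d$.
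\end{remark}

\end{document}
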